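\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{fact}{Fact}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\blin}{\beta_{\rm lin}}

\begin{document}

\title{Index Coding Capacity and Shannon Capacity\\ Are Hard to Approximate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the complexity of estimating the best rate at which a broadcast station can serve $N$ users with side information, when codes may be nonlinear and arbitrarily long. Under the Exponential Time Hypothesis, no polynomial time algorithm approximates this rate within a factor $2^{(\log N)^{1-\epsilon}}$, for any $\epsilon>0$. Even a constant factor requires time $N^{(\log N)^{1-o(1)}}$. The same holds for the stable throughput of dynamic index coding, for the Shannon capacity of a graph, and for the binary fractional Haemers bound. One reduction gives all of these results. It maps satisfiable formulas to graphs on which XOR coding over cliques is exactly optimal, and unsatisfiable formulas to graphs on which a very long linear code is far better.
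\end{abstract}

\section{Introduction}

Suppose a station serves $N$ users over a shared noiseless channel. Every user wants its own packet and has cached some of the packets wanted by the others. We describe the caches by a graph $G$ on the users, in which neighbors hold each other's packets. Three users that form a triangle are served by one transmission, the XOR of their packets. Three users with no edges among them need three transmissions. In general, the number of transmissions lies between the independence number $\alpha(G)$ and the clique cover number $\overline\chi(G)$.

Finding the best code is the \emph{index coding problem} of Birk and Kol \cite{bk}. Scalar linear codes are described by a minimum rank problem \cite{bbjk}, but one can do better with nonlinear codes \cite{ls} and with long blocks \cite{ahlsw}. The fundamental quantity is therefore the \emph{broadcast rate} $\beta(G)$, the number of transmitted bits per packet bit when all codes are allowed. Neely, Saber Tehrani, and Zhang \cite{ntz} introduce a dynamic version with random arrivals. They regard the unrestricted problem as apparently intractable, and optimize throughput over a prescribed set of simple codes. This leaves a basic question: Can one estimate, even roughly, how much better the best code would do?

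The best known polynomial time approximation factor for $\beta(G)$ is $O(N/\log^2N)$ \cite{ch-alg}, which improves on \cite{bkl}. Known hardness of approximation results restrict the code. The optimal scalar linear length over a fixed finite field is NP-hard to compute \cite{peeters}, and to approximate within any constant \cite{ch-hard}. Work in \cite{langberg} excludes constant factors for a fixed packet size, under a variant of the Unique Games Conjecture. For unrestricted codes, recent work in \cite{chen} shows that deciding whether a given rate can be strictly improved is undecidable for directed side information. That reduction supplies no gap, and it draws no conclusion about approximation. A similar difficulty arises for the Shannon capacity $\Theta(G)$ \cite{shannon}, which is also a limit over block lengths. Alon and Lubetzky \cite{al} pointed out that not even NP-hardness was known for it. We know of no published result that excludes a factor of $2$ for either $\beta$ or $\Theta$.

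This paper excludes almost polynomial factors for both, under the Exponential Time Hypothesis (ETH). The usual reductions turn a satisfying assignment into a good code, and must then rule out all good codes for an unsatisfiable formula. We exchange the two cases. A satisfying assignment gives a large independent set, which limits every code at once. The work lies in turning \emph{unsatisfiability} into a good code. This is possible because the code may be enormously long, and the reduction never has to write it down.

The construction combines several earlier ideas. The graph is a consistency graph in the sense of \cite{fglss}. Indexing coordinates by all truth tables comes from amortized branching programs \cite{potechin} and amortized secret sharing \cite{aa}, and multiplying by reversible register updates comes from \cite{boc}. Bounding a rank by concentration of monomial degrees is in the tradition of \cite{smolensky}\cite{de}. We also use the two-server private information retrieval scheme of \cite{dg}\cite{lvw}, and a clique arrangement like that of coded caching \cite{man}. Fields of two characteristics are played against each other, as in \cite{alon}\cite{ls}. The new tools are two factorization theorems for matrices of functions, Theorems \ref{thm:degree} and \ref{thm:local}.

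Section \ref{sec:static} gives the model and the main theorem. Sections \ref{sec:degree} and \ref{sec:local} develop the factorization theorems, and Section \ref{sec:reduction} uses them to complete the reduction. Section \ref{sec:dynamic} treats random arrivals. Logarithms are to base 2.

\section{The Static Broadcast Rate Problem}\label{sec:static}

Let $G$ be an undirected graph with $N$ vertices. User $v$ wants a packet $x_v\in\{0,1\}^t$ and knows $x_u$ for every neighbor $u$. Let $\beta_t(G)$ be the least number of broadcast bits from which every user can always decode, with arbitrary encoding and decoding functions. Define:
\[ \beta(G)=\inf_{t\ge1}\frac{\beta_t(G)}{t},\qquad \Theta(G)=\sup_{p\ge1}\alpha(G^{\boxtimes p})^{1/p}. \]
Here $G^{\boxtimes p}$ is the strong power. Two distinct $p$-tuples are nonadjacent in it when, in some coordinate, they are distinct and nonadjacent in $G$.

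\subsection{Bounds from Linear Codes}

A \emph{$(t,r)$-code} over a field assigns to each vertex $v$ a $t\times r$ matrix $B_v$ and an $r\times t$ matrix $A_v$ such that:
\begin{equation}\label{eq:code}
 B_vA_v=I_t,\qquad B_uA_v=0\quad\text{for distinct nonadjacent $u,v$.}
\end{equation}
Let $\blin(G)$ be the infimum of $r/t$ over all such codes over $\F_2$. This is the binary vector linear index coding rate. It is also the fractional version \cite{blasiak}\cite{bc} of the Haemers bound \cite{haemers}.

\begin{fact}\label{fact:sandwich}
We have $\alpha\le\beta\le\blin\le\overline\chi$ and $\alpha\le\Theta\le\blin$. A $(t,r)$-code over $\F_4$ gives a $(2t,2r)$-code over $\F_2$.
\end{fact}

These statements are standard. Once all packets outside an independent set are fixed, the broadcast must determine all packets inside it, so $\alpha\le\beta$. Given \eqref{eq:code}, the station sends $\sum_vA_vx_v$, and user $u$ applies $B_u$ and cancels the terms of its neighbors. A clique cover gives a code with $t=1$. Taking Kronecker products in \eqref{eq:code} gives $\alpha(G^{\boxtimes p})t^p\le r^p$. Finally, $\F_4$ embeds in the ring of $2\times2$ binary matrices.

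\subsection{The Hardness Theorem}

\begin{thm}\label{thm:main}
There is a deterministic algorithm that takes a 3CNF formula $\varphi$ with $m$ clauses and an integer $1\le\gamma\le m$, and outputs a graph $G$ and a positive integer $K$ such that:
\begin{itemize}
\item If $\varphi$ is satisfiable, then $\alpha(G)=\overline\chi(G)=K$.
\item If $\varphi$ is unsatisfiable, then $\blin(G)\le2^{-\gamma}K$.
\end{itemize}
The running time and the number of vertices are at most $2^{\sqrt{\gamma m}\,\cdot\, m^{o(1)}}$, where the $o(1)$ term does not depend on $\gamma$.
\end{thm}
\begin{IEEEproof}
See Section \ref{sec:reduction}.
\end{IEEEproof}

By the sparsification lemma \cite{ipz}, ETH implies that satisfiability of 3CNF formulas with $m$ clauses cannot be decided in deterministic time $2^{o(m)}$. We say an algorithm approximates a graph parameter $\psi$ \emph{within a factor $R$} if its output lies between $\psi(G)/R$ and $R\psi(G)$.

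\begin{cor}\label{cor:eth}
Assume ETH. Let $\psi$ be any graph parameter with $\alpha\le\psi\le\blin$, such as $\beta$, $\Theta$, or $\blin$. For $0<\theta<1$ and $\epsilon>0$, no deterministic algorithm with running time $2^{O((\log N)^{2-\theta-\epsilon})}$ approximates $\psi$ within a factor $2^{(\log N)^\theta}$.
\end{cor}
\begin{IEEEproof}
We may assume $\epsilon<1-\theta$. Choose $a$ with $1/(2-\theta)<a<1/(2-\theta-\epsilon)$, so that $(1+\theta a)/2<a<1$. Apply Theorem \ref{thm:main} with $\gamma=\lceil2m^{\theta a}\rceil+1$. For large $m$, the reduction takes time at most $2^{m^a}$ and $\log N\le m^a$. The approximation factor is then less than $2^{\gamma/2}$. Hence the estimate exceeds $2^{-\gamma/2}K$ exactly when $\varphi$ is satisfiable. The total time is $2^{o(m)}$, because $a(2-\theta-\epsilon)<1$.
\end{IEEEproof}

Taking $\theta$ near 1 and near 0 gives the two statements in the abstract. The proof of Theorem \ref{thm:main} uses the following form of the PCP theorem with nearly linear size.

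\begin{fact}[Dinur \cite{dinur}, building on \cite{bss}]\label{fact:pcp}
There are a constant $\eta>0$ and a polynomial time map from 3CNF formulas $\varphi$ with $m$ clauses to 3CNF formulas $\varphi'$ with $m(\log m)^{O(1)}$ variables and clauses, with the following property. If $\varphi$ is satisfiable, so is $\varphi'$. Otherwise, every assignment violates at least a fraction $\eta$ of the clauses of $\varphi'$.
\end{fact}

\section{Low-Degree Factorizations}\label{sec:degree}

For an assignment $y$, form a diagonal matrix $D(y)$ that records which tests from some list are passed by $y$. If no assignment passes many tests, then $D(y)$ always has low rank. It thus factors through a small space, but the factors may be arbitrary functions of $y$. This section shows that many copies of $D(y)$ together have factors of low degree.

Matrices in this section are over $\F_2$ and are functions of $y\in\F_2^n$. The \emph{degree} of a matrix is the largest degree of an entry, written as a multilinear polynomial. The \emph{width} of a factorization $UV$ is the number of columns of $U$, and its degree is the larger of the degrees of $U$ and $V$. The next lemma says that the ring of all Boolean functions has an approximate representation of degree about $\sqrt n$.

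\begin{lem}\label{lem:ring}
There is an absolute constant $c$ such that the following holds for all integers $n,g\ge1$. For some $t\ge1$, one can assign to every function $f:\F_2^n\to\F_2$ a $t\times t$ matrix $P[f]$ of degree at most $2g$, so that $P[0]=0$, $P[1]=I$, and each matrix of the forms
\begin{equation}\label{eq:defects}
 P[f+f']+P[f]+P[f'],\qquad P[ff']+P[f]P[f'],\qquad P[y_j]+y_jI
\end{equation}
has a factorization of degree at most $cg$ and width at most $ce^{-g^2/(8n)}t$.
\end{lem}
\begin{IEEEproof}
See Appendix A.
\end{IEEEproof}

\begin{thm}\label{thm:degree}
Let $D(y)$ be a $K_0\times K_0$ matrix in which each entry depends on at most $d\ge1$ coordinates of $y\in\F_2^n$. Suppose $D(y)$ has rank at most $k$ for every $y$, where $1\le k\le K_0$. Then for some $t\ge1$, the matrix $D\otimes I_t$ has a factorization of width at most $2kt$ and degree
\[ O\Big(d+\sqrt{n(d+\log K_0)}\Big). \]
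\end{thm}
\begin{IEEEproof}
Choose arbitrary functions $b_{is},a_{si'}$ with $D_{ii'}=\sum_{s=1}^kb_{is}a_{si'}$. Apply Lemma \ref{lem:ring}, with $g$ chosen below, and form the block matrices $B=(P[b_{is}])$ and $A=(P[a_{si'}])$. The factorization $BA$ has width $kt$ and degree at most $2g$.

Call a $t\times t$ matrix a \emph{defect} if it has a factorization of degree at most $(c+2)g+d$ and width at most $ce^{-g^2/(8n)}t$. By \eqref{eq:defects}, block $(i,i')$ of $BA$ differs from $P[D_{ii'}]$ by a sum of at most $2k$ defects. For a monomial $\mu=y_j\mu'$ we have:
\[ P[\mu]+\mu I=\big(P[\mu]+P[y_j]P[\mu']\big)+\big(P[y_j]+y_jI\big)P[\mu']+y_j\big(P[\mu']+\mu'I\big). \]
Repeating this down to $\mu'=1$ shows that $P[\mu]+\mu I$ is a sum of at most $2d$ defects whenever $\deg\mu\le d$. The entry $D_{ii'}$ is a sum of at most $2^d$ such monomials. Thus $P[D_{ii'}]+D_{ii'}I$ is a sum of at most $2^d(2d+1)$ defects.

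It follows that $D\otimes I_t+BA$ is a sum of at most $K_0^2(2k+2^d(2d+1))$ defects, each placed in a single block. This number is $2^{O(d+\log K_0)}$, so some $g=O(\sqrt{n(d+\log K_0)})$ makes their total width at most $t$. Append their left factors to $B$ and their right factors to $A$. The result has width at most $kt+t\le2kt$.
\end{IEEEproof}

\section{Local Factorizations}\label{sec:local}

A row of low degree can still depend on every variable. To obtain a code for a small graph, we need each row of the left factor, and each column of the right factor, to depend on only a few symbols. This section achieves that.

Matrices are now over $\F_4$ and are functions of $z\in\F_3^n$, where $n\ge4$. Fix $\omega\in\F_4$ of multiplicative order 3. The characters $\chi_u(z)=\omega^{u\cdot z}$, for $u\in\F_3^n$, form a basis of the functions from $\F_3^n$ to $\F_4$. The \emph{weight} of $u$, and of $\chi_u$, is $\sum_ju_j$, with each $u_j$ read as an integer in $\{0,1,2\}$. Weight is subadditive, and at most $(n+1)^w$ vectors have weight at most $w$.

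\subsection{Observers and Cost}

A \emph{system} is a finite set $\cT$ of \emph{observers}, together with a linear map $L_\tau:\F_3^n\to\F_3^s$ for each $\tau\in\cT$. We say $\tau$ \emph{sees} $L_\tau z$. The \emph{size} of the system is $\log|\cT|+s$. In a product $\cT\times\cT'$, observer $(\tau,\tau')$ sees both $L_\tau z$ and $L_{\tau'}z$, so sizes add.

A matrix with rows indexed by $\cT$ is \emph{row-local} if each row $\tau$ is a function of $L_\tau z$. \emph{Column-local} matrices are defined in the same way. For a matrix $X$ with both rows and columns indexed by $\cT$, define $\cost(X)$ as the least value of $r/|\cT|$ over factorizations $X=UV$ of width $r$ with $U$ row-local and $V$ column-local. The cost is infinite if no such factorization exists. A row-local square matrix has cost at most 1, since $X=XI$. For matrices of finite cost, concatenating, tensoring, and transposing the factors gives:
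\[ \cost(X+Y)\le\cost(X)+\cost(Y),\qquad \cost(X\otimes Y)\le\cost(X)\cost(Y),\qquad\cost(X^T)=\cost(X). \]
Here $X\otimes Y$ is measured on the product system.

\subsection{Approximating One Character}

The first step is a single small system that can represent any one variable, up to an error of small cost.

\begin{lem}\label{lem:one}
There is a system $\cS$ of size $n^{o(1)}$, constructible in time $2^{n^{o(1)}}$, with the following property. For each $j\in\{1,\ldots,n\}$ there is a matrix $M_j$ on $\cS$ such that $\cost(M_j)\le n^{-6}$ and $\omega^{z_j}(I+M_j)$ is row-local.
\end{lem}
\begin{IEEEproof}
See Appendix B.
\end{IEEEproof}

The second step handles a product of variables. It is important that the right factor $V$ below is the same for all characters.

\begin{lem}\label{lem:character}
Let $q$ be an integer with $1\le q\le n^2$, and put $\varepsilon=(8n^{-6})^q$. On the system $\cS^{2q}$ there is a column-local matrix $V$ with at most $2|\cS|^{2q}$ rows such that the following holds. For every $u$ of weight at most $q$ there are a square matrix $E_u$ and a row-local matrix $U_u$ with:
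\[ \cost(E_u)\le\varepsilon,\qquad\chi_u(I+E_u)=U_uV. \]
\end{lem}
\begin{IEEEproof}
Form a list in which each index $j$ occurs $u_j$ times. We expand the identity on $\cS^{2q}$ one tensor factor at a time, from left to right. If the list is nonempty and starts with $j$, split the current factor as $I=(I+M_j)+M_j$. Call the first branch a success, and remove the first entry of the list in that branch. Call the second branch a failure, and keep the list. Once the list is empty, leave the remaining factors equal to $I$.

This writes the identity as a sum of at most $4^q$ Kronecker products. Let $E_u$ be the sum of those whose list is never emptied. Each has fewer than $q$ successes and more than $q$ failures. Since $\cost(I+M_j)\le2$, we get $\cost(E_u)\le4^q2^qn^{-6q}=\varepsilon$.

The other terms sum to $I+E_u$. Multiply such a term by $\chi_u$, placing one scalar $\omega^{z_j}$ on each success with index $j$. Every tensor factor is now $I$, $\omega^{z_j}(I+M_j)$, or $M_j$ for some $j$. Let $V_0$ be formed by stacking $I$ and the right factors of least-width local factorizations of $M_1,\ldots,M_n$. It is column-local and has at most $(1+n^{-5})|\cS|$ rows. Each of the three kinds of factor equals a row-local matrix times $V_0$. We can thus take $V=V_0^{\otimes2q}$, noting that $(1+n^{-5})^{2q}\le2$.
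\end{IEEEproof}

\subsection{From Low Degree to Low Cost}

We now substitute these approximations into a factorization. The errors have low rank but involve characters that no observer can see. The proof arranges for those terms to cancel exactly.

\begin{thm}\label{thm:local}
Let $q$ be an integer with $1\le q\le n^2$, and let $D$ be a row-local square matrix on a system $\cT$. Suppose $D=BA$ is a factorization of width $r$ in which all entries of $B$ and $A$ are linear combinations of characters of weight at most $q/2$. Then on $\cT\times\cS^{6q}$ we have:
\[ \cost(D\otimes I)\le\frac{4r}{|\cT|}+2^{-q-1}. \]
\end{thm}
\begin{IEEEproof}
Write $B=\sum_u\chi_uB_u$ and $A=\sum_v\chi_vA_v$ with constant coefficient matrices. There are at most $(n+1)^q$ pairs $(u,v)$. Put $H_u=I+E_u$, using Lemma \ref{lem:character}, and view $\cS^{6q}$ as three copies of $\cS^{2q}$. Define:
\begin{align*}
 Y_1&=\sum_{u,v}B_uA_v\otimes\chi_uH_u\otimes\chi_vH_v^T\otimes I,\\
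 Y_2&=\sum_{u,v}B_uA_v\otimes I\otimes I\otimes\chi_{u+v}H_{u+v},\\
 Y_3&=D\otimes I\otimes I\otimes I.
\end{align*}
In characteristic 2 we have $Y_3=Y_1+(Y_1+Y_2)+(Y_2+Y_3)$. We bound the three costs in turn.

First, because $V$ does not depend on the character:
\[ Y_1=\Big(\sum_uB_u\otimes U_u\otimes V^T\otimes I\Big)\Big(\sum_vA_v\otimes V\otimes U_v^T\otimes I\Big). \]
The left factor is row-local and the right factor is column-local. Hence $\cost(Y_1)\le4r/|\cT|$.

Second, fix $u,v$. Put $\chi=\chi_{u+v}$, $H=H_u\otimes H_v^T$, and $E=I+H$. Lemma \ref{lem:character} gives $\cost(\chi H)\le4$ and $\cost(E)\le2\varepsilon+\varepsilon^2\le3\varepsilon$. It also gives $\cost(\chi H_{u+v})\le2$. Now:
\begin{align*}
 \chi H\otimes I+I\otimes\chi H_{u+v}&=\chi H\otimes(H_{u+v}+E_{u+v})+(H+E)\otimes\chi H_{u+v}\\
 &=\chi H\otimes E_{u+v}+E\otimes\chi H_{u+v}.
\end{align*}
Two terms cancel here because $\chi$ is a scalar. The last line has cost at most $10\varepsilon$. The constant matrix $B_uA_v$ has cost at most 1, so $\cost(Y_1+Y_2)\le10(n+1)^q\varepsilon$.

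Third, the character expansion of $D$ is $\sum_w\chi_wD_w$, where $D_w=\sum_{u+v=w}B_uA_v$ and $w$ has weight at most $q$. Therefore:
\[ Y_2+Y_3=\sum_w\chi_wD_w\otimes I\otimes I\otimes E_w. \]
Row $\tau$ of $D$ is a function of $L_\tau z$, so its expansion contains only characters that are functions of $L_\tau z$. Thus each $\chi_wD_w$ is row-local, and $\cost(Y_2+Y_3)\le(n+1)^q\varepsilon$.

For $n\ge4$ we have $11(n+1)^q\varepsilon\le11\cdot100^{-q}\le2^{-q-1}$, which gives the stated bound.
\end{IEEEproof}

\section{The Reduction}\label{sec:reduction}

This section proves Theorem \ref{thm:main}. We may assume $m$ is large. Smaller formulas can be solved directly, and answered with a single vertex and $K=1$ or $K=2^\gamma$.

\subsection{The Side Information Graph}

Apply Fact \ref{fact:pcp} to obtain $\varphi'$. After adding unused variables, it has $n$ variables and at most $n$ clauses, where $m\le n\le m(\log m)^{O(1)}$. A vector $z\in\F_3^n$ represents the Boolean assignment $y(z)$ given by:
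\begin{equation}\label{eq:bits}
 y_j(z)=\omega^{z_j}+\omega^{2z_j}=\begin{cases}0&\text{if }z_j=0,\\1&\text{otherwise.}\end{cases}
\end{equation}

Put $\ell=\lceil(\gamma+4)/\eta\rceil$. A \emph{test} is an ordered $\ell$-tuple of clauses of $\varphi'$, with repetition allowed. It is \emph{passed} when all its clauses are satisfied. Let $\cT_0$ be the system of all $K_0\le n^\ell$ tests, in which a test sees the at most $3\ell$ coordinates of $z$ that occur in it. Define:
\[ q=\big\lceil c_1\sqrt{n\gamma\log n}\,\big\rceil,\qquad\cT=\cT_0\times\cS^{6q},\qquad K=|\cT|, \]
where $c_1\ge1$ is a sufficiently large absolute constant. For large $m$ we have $\gamma\le q\le n^2$.

The vertices of $G$ are the pairs $(\tau,a)$ such that $\tau\in\cT$, $a$ is in the image of $L_\tau$, and the coordinates recorded in $a$ pass the test of $\tau$. Two distinct vertices $(\tau,a)$ and $(\tau',a')$ are adjacent \emph{unless} some $z\in\F_3^n$ satisfies:
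\begin{equation}\label{eq:consistent}
 L_\tau z=a,\qquad L_{\tau'}z=a'.
\end{equation}
The system $\cT$ has size $O(\gamma\log n)+qn^{o(1)}=\sqrt{\gamma m}\cdot m^{o(1)}$, and \eqref{eq:consistent} is decided by Gaussian elimination. This gives the claimed bounds on the running time and the number of vertices.

\subsection{Satisfiable Formulas}

Vertices with the same observer form a clique, so $\overline\chi(G)\le K$. If $y(z)$ satisfies $\varphi'$, then the $K$ pairs $(\tau,L_\tau z)$ are vertices, and no two are adjacent. Since $\alpha\le\overline\chi$, we get $\alpha(G)=\overline\chi(G)=K$.

\subsection{Unsatisfiable Formulas}

Let $D(y)$ be the diagonal $K_0\times K_0$ matrix with a 1 for each test passed by $y$ and zeros elsewhere. Let $k\ge1$ be its largest rank. By Fact \ref{fact:pcp}:
\[ k\le(1-\eta)^\ell K_0\le2^{-\gamma-4}K_0. \]
Theorem \ref{thm:degree}, with $d=3\ell$, factors $D\otimes I_t$ with width at most $2kt$ and degree $\Delta=O(\sqrt{n\gamma\log n})$. We fix $c_1$ so that $q\ge4\Delta$. After the substitution \eqref{eq:bits}, both factors involve only characters of weight at most $2\Delta\le q/2$.

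Regard $[t]=\{1,\ldots,t\}$ as a system whose observers see nothing. Then $D(y(z))\otimes I_t$ is row-local on $\cT_0\times[t]$. Theorem \ref{thm:local} bounds its cost, after tensoring with the identity on $\cS^{6q}$, by $8k/K_0+2^{-q-1}\le2^{-\gamma}$.

Reordering indices, we obtain a row-local matrix $\widehat B$ and a column-local matrix $\widehat A$ on $\cT\times[t]$ whose product has width $r\le2^{-\gamma}Kt$. For every $z$, the $t\times t$ block $(\tau,\tau')$ of $\widehat B(z)\widehat A(z)$ is $I_t$ if $\tau=\tau'$ and the test of $\tau$ is passed. Otherwise the block is zero.

For a vertex $v=(\tau,a)$, pick any $z$ with $L_\tau z=a$. Let $B_v$ consist of the $t$ rows of $\widehat B(z)$ that belong to $\tau$, and let $A_v$ consist of the corresponding columns of $\widehat A(z)$. By locality these do not depend on the choice of $z$, and $B_vA_v=I_t$. Two distinct nonadjacent vertices $u,v$ have different observers and admit a common $z$ by \eqref{eq:consistent}. Evaluating at that $z$ gives $B_uA_v=0$.

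We have found a $(t,r)$-code over $\F_4$. Fact \ref{fact:sandwich} gives $\blin(G)\le r/t\le2^{-\gamma}K$, and Theorem \ref{thm:main} follows. Note that $t$ and the factorizations occur only in this analysis. The graph does not depend on them.

\section{Dynamic Index Coding}\label{sec:dynamic}

In the model of \cite{ntz}, let packets for each user $v$ arrive at rate $\lambda$, and let them be cached at the neighbors of $v$. A coding action $a$ takes $T(a)$ slots and delivers $\mu_v(a)$ packets to each user $v$ without error. By \cite[Theorem 2]{ntz}, a finite set of actions can make all queues rate stable exactly when some probability distribution $p$ on the set satisfies:
\begin{equation}\label{eq:stable}
 \lambda\sum_ap(a)T(a)\le\sum_ap(a)\mu_v(a)\qquad\text{for all }v.
\end{equation}
Let $\lambda^*(G)$ be the supremum of the rates $\lambda$ supported by any finite set of actions.

\begin{cor}
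The conclusion of Corollary \ref{cor:eth} also holds for $\lambda^*$.
\end{cor}
\begin{IEEEproof}
It is enough to show $\alpha\le1/\lambda^*\le\blin$. The users in an independent set hold none of each other's packets, so any action $a$ delivers at most $T(a)$ packets to them in total. Summing \eqref{eq:stable} over a largest independent set gives $\lambda\alpha(G)\le1$. In the other direction, a binary $(t,r)$-code applied to each bit position is an action with $T=r$ and $\mu_v=t$ for all $v$. It supports $\lambda=t/r$.
\end{IEEEproof}

\section{Conclusions}

Under ETH, no efficient algorithm can tell whether XOR coding over cliques is exactly optimal for a broadcast network or loses an almost polynomial factor. The unrestricted capacity is therefore hard even to estimate, which supports the use of code-constrained regions in \cite{ntz}. The same graphs show that Shannon capacity is hard to approximate.

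We have not proved NP-hardness, or hardness within a factor $N^\delta$ for a fixed $\delta>0$. The square root in Theorem \ref{thm:degree} makes the reduction subexponential rather than polynomial, and it also limits the gap. Removing these two restrictions is a natural next problem.

\section*{Appendix A --- Proof of Lemma \ref{lem:ring}}

Put $\delta=e^{-g^2/(8n)}$. For $t\times t$ matrices, write $X\approx Y$ if $X+Y$ has a factorization of degree $O(g)$ and width $O(\delta t)$, with absolute implied constants. The relation is preserved by a bounded number of additions, and of multiplications by matrices of degree $O(g)$. Each conclusion below uses a bounded number of such steps.

\emph{Step 1: Registers.} A register holds a pair $(o,h)$, consisting of an offset $o\in\F_2^n$ and a table $h:\F_2^n\to\F_2$. Take four registers, numbered $0,1,2,3$, and let $t$ be the number of joint states. Our matrices act on the $\F_2$-space with these states as a basis. Matrices that act on different registers commute. We identify a permutation of the states with its matrix. If $Q$ is an involution of the states and $\phi$ is a function on them, then $Q\diag(\phi)Q=\diag(\phi\circ Q)$.

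For $s\in\F_2^n$, let $X_i^s$ replace $(o_i,h_i)$ by $(o_i+s,h_i(\cdot+s))$. The offsets make this a free action of $\F_2^{4n}$ on the states. Put $J_{ij}=I+X_i^{e_j}$, where $e_j$ is the $j$th unit vector. These $4n$ matrices commute and square to zero. Let $\cJ$ be the ideal they generate in the commutative algebra generated by the shifts. Every element of $\cJ$ squares to zero, and $\cJ^{g+1}$ is spanned by products of more than $g$ distinct $J_{ij}$. We claim:
\begin{equation}\label{eq:tail}
 \text{If $Y$ has degree $O(g)$ and $Y(y)\in\cJ^{g+1}$ for all $y$, then $Y\approx0$.}
\end{equation}

To see this, choose one state in each orbit, and apply to it all $2^{4n}$ products of distinct $J_{ij}$. Since the action is free, the resulting vectors form a basis. Call the number of factors the \emph{level} of a basis vector. Let $\Pi_-$ and $\Pi_+$ be the coordinate projections, in this basis, onto levels below $2n-g/2$ and above $2n+g/2$. Levels have the binomial distribution with parameters $4n$ and $1/2$, so Hoeffding's inequality bounds both ranks by $\delta t$. Elements of $\cJ^{g+1}$ raise the level by more than $g$. Hence:
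\[ Y=Y\Pi_-+\Pi_+Y(I+\Pi_-). \]
Factoring the constant matrices $\Pi_\pm$ through their ranks proves \eqref{eq:tail}.

\emph{Step 2: Reading a table with low degree.} Let $X_*^s=X_0^sX_1^sX_2^sX_3^s$ and $J_{*j}=I+X_*^{e_j}\in\cJ$. For $i\in\{0,1,2,3,*\}$ we have:
\[ X_i^y=\prod_{j=1}^n(I+y_jJ_{ij}). \]
Expand this product, and let $S_i(y)$ be the sum of the terms of degree at most $g$. Then $S_i+X_i^y\in\cJ^{g+1}$. Also $S_i^2=I$ exactly, because $S_i+I\in\cJ$. By \eqref{eq:tail}, we have $S_*\approx S_0S_1S_2S_3$.

For $i\in\{0,1,2,3\}$, put $Z_i=\diag(h_i(0))$ and $R_i=S_iZ_iS_i$. The matrix $R_i$ acts only on register $i$ and has degree at most $2g$. It stands in for $X_i^yZ_iX_i^y=\diag(h_i(y))$. The factors on the other three registers cancel in pairs, so:
\begin{equation}\label{eq:reader}
 S_*Z_iS_*\approx R_i.
\end{equation}

\emph{Step 3: Table updates.} Define the following involutions, which leave the offsets alone:
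\[ C_i:\ h_i\leftarrow h_i+h_0\quad(i\ne0),\qquad W:\ h_3\leftarrow h_3+h_1h_2,\qquad T_i^f:\ h_i\leftarrow h_i+f. \]
We have $C_iZ_iC_i=Z_i+Z_0$ and $WZ_3W=Z_3+Z_1Z_2$, and $W$ commutes with $Z_1$ and $Z_2$. Both $C_i$ and $W$ commute with all simultaneous shifts $X_*^s$, and hence with $S_*$. Conjugating these relations by $S_*$ and using \eqref{eq:reader} gives:
\begin{equation}\label{eq:gates}
 C_iR_iC_i\approx R_i+R_0,\qquad WR_3W\approx R_3+R_1R_2,\qquad WR_1W\approx R_1,\qquad WR_2W\approx R_2.
\end{equation}

Now define:
\[ P[f]=T_0^fR_0T_0^f+R_0. \]
This matrix has degree at most $2g$, and $P[0]=0$. It acts only on register 0, so it commutes exactly with $W$ and with every $T_i^{f'}$ for $i\ne0$.

Fix $i\ne0$. Since $T_0^f$ commutes with $R_i$, the matrix $C_iT_0^fC_i=T_0^fT_i^f$ commutes with $C_iR_iC_i$. By \eqref{eq:gates}, this gives $T_i^fR_iT_i^f+T_0^fR_0T_0^f\approx R_i+R_0$. In other words:
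\begin{equation}\label{eq:add}
 T_i^fR_iT_i^f\approx R_i+P[f]\qquad(i=1,2,3).
\end{equation}

\emph{Step 4: Sums and products.} Conjugate $R_1$ by both sides of $T_1^{f+f'}=T_1^fT_1^{f'}$ and apply \eqref{eq:add}. This yields $P[f+f']\approx P[f]+P[f']$.

For tables $a,b$, let $W_{a,b}=T_1^aT_2^bWT_1^aT_2^b$. This involution adds $(h_1+a)(h_2+b)$ to $h_3$ and changes nothing else. Conjugation by it fixes every $P[f]$. By \eqref{eq:gates} and \eqref{eq:add}, it fixes $R_1$ and $R_2$ up to $\approx$, and:
\[ W_{a,b}R_3W_{a,b}\approx R_3+(R_1+P[a])(R_2+P[b]). \]
Adding the four updates shows that $T_3^{ff'}=W_{0,0}W_{f,0}W_{0,f'}W_{f,f'}$. Conjugating $R_3$ by both sides gives:
\[ P[ff']\approx\big(R_1+(R_1+P[f])\big)\big(R_2+(R_2+P[f'])\big)=P[f]P[f']. \]

\emph{Step 5: Constants and coordinates.} The matrix $T_0^1$ commutes with $S_0$ and conjugates $Z_0$ to $Z_0+I$. Thus $P[1]=S_0^2=I$.

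Let $f$ be the $j$th coordinate function. Put $X=I+y_jJ_{0j}=X_0^{y_je_j}$, and let $S'$ be the truncation of $\prod_{j'\ne j}(I+y_{j'}J_{0j'})$ to degree $g$. Then $(S')^2=I$, and $S_0\approx S'X=XS'$ by \eqref{eq:tail}. Hence $R_0\approx S'(XZ_0X)S'$, where $XZ_0X=\diag(h_0(y_je_j))$. The matrix $T_0^f$ commutes with $S'$, because $f$ is invariant under shifts in the other coordinates. Conjugation by $T_0^f$ adds $f(y_je_j)I=y_jI$ to $XZ_0X$. Therefore $P[f]\approx y_j(S')^2=y_jI$, and all three parts of \eqref{eq:defects} hold. \hfill$\blacksquare$

\section*{Appendix B --- Proof of Lemma \ref{lem:one}}

The first two steps recall the matching vectors of \cite{bbr}\cite{grolmusz} and the retrieval scheme of \cite{dg}\cite{lvw}, in the form needed here.

\emph{Step 1: Matching vectors.} We construct $\xi_i,\zeta_i\in\mathbb{Z}_6^b$ for $1\le i\le n$, with $b=n^{o(1)}$, such that:
\begin{equation}\label{eq:mv}
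 \langle\xi_j,\zeta_j\rangle=0,\qquad\langle\xi_i,\zeta_j\rangle\in\{1,3,4\}\quad(i\ne j).
\end{equation}
Identify the indices with distinct binary strings of length $\nu=\lceil\log n\rceil$. Let $d_j(x)$ be the Hamming distance from $x\in\{0,1\}^\nu$ to $j$. For $p\in\{2,3\}$, let $p^{k_p}$ be the least power of $p$ that exceeds $\sqrt\nu$. By Lucas' theorem, the expression
\[ 1-\prod_{i=0}^{k_p-1}\bigg(1-\binom{d_j(x)}{p^i}^{p-1}\bigg)\pmod p \]
is 0 if $p^{k_p}$ divides $d_j(x)$, and is 1 otherwise. Each binomial coefficient is an elementary symmetric polynomial in the bits of $x\oplus j$. Thus the expression has degree less than $p^{k_p}\le3\sqrt\nu$ in $x$.

Combine the two multilinear polynomials into one over $\mathbb{Z}_6$ by the Chinese remainder theorem. Its values lie in $\{0,1,3,4\}$. It vanishes only at $x=j$, because $2^{k_2}3^{k_3}>\nu$. Let $\zeta_j$ be its vector of coefficients on the multilinear monomials of degree at most $3\sqrt\nu$, and let $\xi_i$ list the values of those monomials at $x=i$. Then \eqref{eq:mv} holds with $b\le(\nu+1)^{3\sqrt\nu}=n^{o(1)}$. The vectors can be computed in time polynomial in $n$.

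\emph{Step 2: Splitting a variable in two.} For $w\in\F_2^b$, define the following linear functions of $z$:
\[ F(w)=\sum_{i=1}^nz_i(-1)^{\langle\xi_i,w\rangle}(1,\xi_i)\in\F_3^{b+1},\qquad a_j(w)=-(-1)^{\langle\xi_j,w\rangle}\big\langle F(w),(1,-\zeta_j)\big\rangle\in\F_3. \]
Vectors over $\mathbb{Z}_6$ are reduced modulo 2 in exponents and in arguments of $F$ and $a_j$, and modulo 3 elsewhere. In the sum $a_j(w)+a_j(w+\zeta_j)$, the coefficient of $z_i$ is:
\[ -(-1)^{\langle\xi_i+\xi_j,w\rangle}\big(1-\langle\xi_i,\zeta_j\rangle\big)\big(1+(-1)^{\langle\xi_i,\zeta_j\rangle}\big). \]
By \eqref{eq:mv}, this is zero in $\F_3$ when $i\ne j$. When $i=j$ it is $-2=1$. Hence:
\begin{equation}\label{eq:split}
 z_j=a_j(w)+a_j(w+\zeta_j).
\end{equation}

\emph{Step 3: Cost $1/22$.} Take as observers all tuples $(i;p_1,\ldots,p_{22})$ with $1\le i\le22$ and $p_1,\ldots,p_{22}\in\F_2^b$. Such an observer sees $F(p_1),\ldots,F(p_{22})$. This system has size $O(b)$ and does not depend on $j$.

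Fix $j$. For each tuple $(w_1,\ldots,w_{22})$, form a class of observers $\tau_1,\ldots,\tau_{22}$. The observer $\tau_i$ has first entry $i$, has $p_i=w_i$, and has $p_{i'}=w_{i'}+\zeta_j$ for $i'\ne i$. These classes partition the system. Let $M_j$ be zero between different classes, and within a class put:
\[ M_j(\tau_i,\tau_{i'})=\omega^{a_j(w_i)}\,\omega^{-a_j(w_{i'})}. \]
Since $\tau_i$ sees $F(w_i)$, this is a local factorization with one inner coordinate per class. Thus $\cost(M_j)\le1/22$.

The diagonal of $I+M_j$ is zero. By \eqref{eq:split}, the entry of $\omega^{z_j}(I+M_j)$ at $(\tau_i,\tau_{i'})$, for $i'\ne i$, is $\omega^{a_j(w_i)+a_j(w_{i'}+\zeta_j)}$. The observer $\tau_i$ sees both $F(w_i)$ and $F(w_{i'}+\zeta_j)$, so this matrix is row-local.

\emph{Step 4: Reducing the cost.} Suppose $\omega^{z_j}(I+M)$ is row-local on some system, and $\cost(M)\le\rho\le1$. On the fourth power of the system, let $M^{(i)}$ act as $M$ on factor $i$ and as the identity on the others. Let $M'$ be the sum of the 11 products of two or more distinct $M^{(i)}$. Then $\cost(M')\le11\rho^2$, and in characteristic 2:
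\[ I+M'=\sum_{i=1}^4(I+M^{(i)})+(I+M)^{\otimes4}. \]
Since $\omega^{z_j}=(\omega^{z_j})^4$, every term on the right becomes row-local when multiplied by $\omega^{z_j}$. So $\omega^{z_j}(I+M')$ is row-local.

Start from $\rho=1/22$. After $k$ rounds the cost is at most $2^{-2^k}/11$, and the size has been multiplied by $4^k$. Taking $k=\lceil\log(6\log n)\rceil$ gives cost at most $n^{-6}$ and size $O(b\log^2n)=n^{o(1)}$. The resulting system $\cS$ is the same for every $j$, and its observers and their linear maps can be listed in time $2^{n^{o(1)}}$. \hfill$\blacksquare$

\end{document}
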